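\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}

\title[Limit theorems for volumes of random 3-manifolds]{The CLT and the local limit theorem for volumes of random 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Central Limit Theorem, with positive variance, for the hyperbolic volume of the random Heegaard splittings of Dunfield and Thurston and of random mapping tori. We also prove the local limit theorem, and we determine the expected volume up to a bounded error. The step distribution needs only a finite second moment and need not be symmetric. For mapping tori, the results extend to punctured surfaces, and hence to random braids.
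\end{abstract}
\maketitle

\section{Introduction}

A sum of $n$ i.i.d.\ real random variables with finite positive variance obeys three limit theorems of increasing precision. The law of large numbers locates it up to $o(n)$. The Central Limit Theorem (CLT) describes it at the scale $\sqrt n$. For non-lattice summands, the local limit theorem gives the probability that it falls in an interval of fixed length. One can ask for the same three statements for any geometric quantity attached to a product of random group elements.

Here the quantity is the volume of a $3$-manifold. Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $G$ be its mapping class group, with a word length $|\cdot|$. An element $f\in G$ determines two closed $3$-manifolds: the \emph{Heegaard splitting} $M_f$, obtained by gluing two handlebodies by $f$, and the \emph{mapping torus} $T_f$. We write $\vol$ for the hyperbolic volume, which we set to $0$ for non-hyperbolic manifolds. Let $Z_n=X_1\cdots X_n$, where the $X_i$ are i.i.d.\ elements of $G$ with law $\mu$.

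Dunfield and Thurston \cite{DT} proposed $M_{Z_n}$ as a model of a random $3$-manifold. They conjectured that it is typically hyperbolic and that its expected volume grows linearly. Viaggi \cite{V} proved the law of large numbers: if $\mu$ is symmetric and its support is a finite generating set, then $\vol(M_{Z_n})/n$ and $\vol(T_{Z_n})/n$ converge almost surely to the same positive constant. Experiments of Rivin \cite{R} suggest Gaussian fluctuations, but to our knowledge neither the limit law nor the order of the variance has been established. We prove the two remaining limit theorems. Let $\varphi$ denote the standard Gaussian density.

\begin{thm}\label{main}
Let $\mu$ be a probability measure on $G$ with $\E|X_1|^2<\infty$, whose support generates a finite index subgroup of $G$ as a semigroup. There are $v>0$ and $\sigma>0$ such that the following hold, both for $V_n=\vol(M_{Z_n})$ and for $V_n=\vol(T_{Z_n})$.
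\begin{enumerate}
\item $\E V_n=vn+O(1)$ and $\Var(V_n)/n\to\sigma^2$.
\item $(V_n-vn)/(\sigma\sqrt n)$ converges in law to a standard Gaussian.
\item For every $\ell>0$,
\[
\lim_{n\to\infty}\ \sup_{x\in\R}\left|\sigma\sqrt n\,\PP\big(V_n\in[x,x+\ell]\big)-\ell\,\varphi\Big(\frac{x-vn}{\sigma\sqrt n}\Big)\right|=0.
\]
\end{enumerate}
Moreover, $\sup_n\E|\vol(M_{Z_n})-\vol(T_{Z_n})|^2<\infty$.
\end{thm}

In particular, the volume equidistributes modulo any positive real number. Several features separate it from the quantities for which a CLT on $G$ is known.
\begin{enumerate}
\item The volume of $M_f$ is not given by an invariant metric on $G$. No triangle inequality bounds the effect of changing one letter in a long word.
\item Comparisons with metric quantities, such as Brock's \cite{B}, lose a multiplicative constant. For the CLT the error must be $o(\sqrt n)$.
\item For the local theorem, even a bounded error in a volume of order $n$ is too large.
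\end{enumerate}

Our strategy for the CLT comes from the work of Chaudkhari, Gorski and Silva \cite{CGS} on lamplighter groups. They study the length of an optimal traveling salesman path, which depends on the whole trajectory of the walk. A deterministic surgery on this path bounds its \emph{defect}, the failure of additivity at a given time, by the contents of a short window around that time. They then show that the surgery is possible with high probability, and conclude with a variant of a criterion of Mathieu and Sisto \cite{MS}.

We apply this scheme with the hyperbolic metric in place of the optimal path, and with Dehn surgery as the surgery. If we drill a pants decomposition out of a level surface, the manifold splits along thrice-punctured spheres and its volume becomes exactly additive. If the word contains a large multitwist at that level, and the rest of the word does not undo it, then drilling changes the volume very little. Lemma \ref{chain} shows that this can be certified by conditions on consecutive drilled levels, with an error that does not depend on their number. The lemma is precise enough to give the effect of changing one twist exponent up to a small \emph{relative} error. A random word contains linearly many exponents that can be changed independently, and this yields the local theorem and the positivity of $\sigma$. Since we rely on multitwists, we make no claim for walks on subgroups of infinite index, such as the Torelli group.

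\subsection{Background}
Maher \cite{M} proved that random Heegaard splittings are hyperbolic with probability tending to one. Viaggi's law of large numbers compares both models with quasi-Fuchsian manifolds, using the model metrics of Hamenst\"adt and Viaggi \cite{HV}, and the comparison has an error $o(n)$. Central limit theorems on $G$ are known for the Teichm\"uller distance \cite{H} and for the word length \cite{MS}.

Several of our tools have been used before for related purposes. Cutting along thrice-punctured spheres goes back to Adams \cite{A}. Feller, Sisto and Viaggi \cite{FSV} construct hyperbolic metrics on random Heegaard splittings by gluing maximally cusped pieces and then Dehn filling, and we use the same pieces. The asymptotic change of volume under filling is due to Neumann and Zagier \cite{NZ}. We need the uniform estimates of Hodgson and Kerckhoff \cite{HK} and of Futer, Purcell and Schleimer \cite{FPS}. Our decomposition of the step distribution, and the selection of times at which the walk can be modified freely, are modeled on Gou\"ezel's pivoting technique \cite{G}. Deducing a local theorem from a CLT by extracting a Bernoulli part is a classical device; see \cite{DM,PP}.

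\subsection{Organization}
Section \ref{prelim} collects the facts from $3$-manifold topology that we use, and Section \ref{criteria} contains two probabilistic criteria. In Section \ref{determ} we prove the deterministic lemma. In Section \ref{final} we bound the defect and prove Theorem \ref{main}. Punctured surfaces are treated in Subsection \ref{punct}.

\section{Preliminaries}\label{prelim}

\subsection{Handlebodies and mapping tori}
Curves on $\Sigma$ are simple, closed and essential, and are taken up to isotopy. We write $d_{\mathcal C}$ for the distance in the curve graph. A handlebody $U$ always comes with an identification of $\partial U$ with $\Sigma$, and $\mathcal D(U)$ is the set of curves that bound disks in $U$. The group $G$ acts on handlebodies, with $\mathcal D(fU)=f\mathcal D(U)$.

Let $M(U,U')$ be the result of attaching $U$ and $U'$ to the two sides of $\Sigma\times[0,1]$. We fix a handlebody $H$ and set
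\[
M_f=M(H,fH),\qquad T_f=(\Sigma\times\R)\big/\big((x,t)\sim(f(x),t+1)\big).
\]
We also fix a pants decomposition $P$. It has $D=3g-3$ curves, and $\tau$ denotes the product of the Dehn twists about them.

\subsection{Pieces}\label{pieces}
An \emph{end} is a handlebody or a pants decomposition. Given ends $A$ and $B$, not both handlebodies, we build the \emph{piece} $W(A,B)$ from $\Sigma\times[0,1]$. If $A$ is a handlebody, we attach it along $\Sigma\times\{0\}$. Otherwise we remove $A\times\{0\}$. We do the same with $B$ along $\Sigma\times\{1\}$. The boundary of a piece is a union of thrice-punctured spheres.

We call a piece \emph{hyperbolic} if its double has a complete hyperbolic metric of finite volume. By a standard consequence of Mostow--Prasad rigidity, the piece then has a unique finite volume hyperbolic structure with totally geodesic boundary. We denote its volume by $w(A,B)$. These notions are symmetric in $A,B$ and invariant under $G$.

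\begin{lem}\label{thurston}
Let $Q$ be a pants decomposition. The piece $W(A,Q)$ is hyperbolic if $A$ is a pants decomposition with no curve in common with $Q$, or if $A$ is a handlebody with $d_{\mathcal C}(\gamma,\mathcal D(A))\ge3$ for all $\gamma\in Q$.
\end{lem}
\begin{proof}
This is a case of Thurston's hyperbolization theorem for pared acylindrical manifolds \cite{Mo}; see also \cite{FSV}. One has to exclude essential disks and annuli whose boundary avoids the removed curves. The boundary components of such a surface are parallel to removed curves. In $\Sigma\times[0,1]$ there is no essential disk, and an essential annulus would give a common curve. In a handlebody, boundary compression of an essential annulus gives an essential disk disjoint from it. So an essential disk or annulus would put a curve of $Q$ within distance $1$ of $\mathcal D(A)$.
\end{proof}

\begin{lem}\label{spread}
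Let $G_0\le G$ have finite index and let $J\ge2$. There are $b_1,\dots,b_J\in G_0$ such that the decompositions $b_iP$ pairwise have no common curve and, for every end $A$, the piece $W(A,b_iP)$ is hyperbolic for all but at most one $i$.
\end{lem}
\begin{proof}
The vertices of the compression body graph are the non-trivial compression bodies with exterior boundary $\Sigma$, and its edges are given by containment. Maher and Schleimer \cite{MSch} proved that it has infinite diameter.

Let $C_\gamma$ be the vertex obtained by compressing the curve $\gamma$. Disjoint curves bound disks in a common handlebody, so they give vertices at distance at most $2$. Every vertex is within distance $1$ of some $C_\gamma$, and $G_0$ has finitely many orbits of curves. Hence the orbits of $G_0$ are unbounded. Choose the $b_i$ so that the sets $\{C_\gamma:\gamma\in b_iP\}$ are pairwise at distance more than $10$.

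A pants decomposition then shares a curve with at most one $b_iP$. If $U$ is a handlebody and $d_{\mathcal C}(\gamma,\mathcal D(U))\le2$, then $C_\gamma$ is within distance $5$ of $U$, so at most one $b_iP$ contains such a curve. Now apply Lemma \ref{thurston}.
\end{proof}

\begin{lem}\label{linear}
There is $C$ such that, for all $f\in G$, each of $\vol(M_f)$, $\vol(T_f)$, $w(H,fP)$ and $w(P,fP)$ is at most $C(1+|f|)$ whenever it is defined.
\end{lem}
\begin{proof}
Fix a triangulation $\mathcal T$ of $\Sigma$ with $P$ in its $1$-skeleton, and extend it over $H$. For each generator $x$ of $G$, fix a triangulation of $\Sigma\times[0,1]$ that restricts to $\mathcal T$ and $x\mathcal T$ on the two sides. Stacking these triangulates $M_f$ and $T_f$ with $O(1+|f|)$ tetrahedra. In the same way, the doubles of the two pieces are complements of subcomplexes in closed manifolds with $O(1+|f|)$ tetrahedra. Two barycentric subdivisions give triangulations of their compact cores of comparable size. By the Gromov--Thurston theorem \cite[Chapter 6]{T}, the volume is at most a universal constant times the number of tetrahedra.
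\end{proof}

Every homeomorphism between hyperbolic thrice-punctured spheres is isotopic to an isometry. Hence the metrics on hyperbolic pieces $W(A,Q)$ and $W(Q,B)$ fit together along $\Sigma\setminus Q$. At a curve $\gamma\in Q$, take horospherical annuli of the same small circumference in the two pieces. They join to form a flat torus, so the glued metric is complete and has a torus cusp at $\gamma$. The shape of this cusp depends only on these two pieces.

\subsection{Dehn filling}
Let $N$ be an orientable hyperbolic $3$-manifold of finite volume. The \emph{normalized length} of a slope on a cusp is its length on a horospherical torus rescaled to have area $1$. Given slopes on some of the cusps, with normalized lengths $L_1,L_2,\dots$, we call $\kappa=\sum_iL_i^{-2}$ their \emph{weight}.

\begin{thm}[\cite{HK,FPS}]\label{filling}
There are a universal constant $\kappa_0>0$ and a universal function $\rho$, with $\rho(x)\to0$ as $x\to0$, such that the following hold.
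\begin{enumerate}
\item Let $M$ be obtained from $N$ by filling slopes of weight $\kappa\le\kappa_0$. Then $M$ is hyperbolic, the cores of the filling are isotopic to a geodesic link of total length at most $7\kappa$, and
\[
|\vol(N)-\vol(M)-\pi^2\kappa|\le\rho(\kappa)\,\kappa .
\]
\item If a geodesic link in an orientable hyperbolic $3$-manifold of finite volume has total length $\lambda\le\kappa_0$, then its complement is hyperbolic and its meridians have weight at most $\lambda$.
\end{enumerate}
\end{thm}

The existence of the filled structure and the volume estimate are in \cite[Theorems 5.11 and 5.12]{HK}. There the loss of volume is placed between two explicit functions of $\kappa$ alone, both asymptotic to $\pi^2\kappa$. Unfilled cusps correspond to letting their coefficients tend to infinity. The statements about lengths follow from \cite[Corollary 6.13]{FPS}, which gives
\[
\frac{2\pi}{\kappa^{-1}+16.17}<\lambda<\frac{2\pi}{\kappa^{-1}-28.78}
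\]
as soon as either $\kappa$ or the total length $\lambda$ is below a universal constant.

If $W(A,Q)$ and $W(Q,B)$ are hyperbolic, we write $\kappa(A,Q,B)$ for the weight of the meridians of $Q$ in their union. This number is invariant under $G$.

\begin{lem}\label{twist}
Suppose that $W(A,P)$ and $W(P,B)$ are hyperbolic. There are $t_\gamma\in\R$ and $h_\gamma>0$, for $\gamma\in P$, such that for all $k\in\Z$,
\[
\kappa(\tau^{-k}A,P,B)=\kappa(A,P,\tau^kB)=\sum_{\gamma\in P}\frac{h_\gamma}{(t_\gamma+k)^2+h_\gamma^2}\le\sum_{\gamma\in P}\frac1{2|t_\gamma+k|}.
\]
\end{lem}
\begin{proof}
The first equality is invariance under $G$. The map $\tau^k$ carries $W(P,B)$ to $W(P,\tau^kB)$, and on $\Sigma$ it is the identity away from $P$. So replacing $B$ by $\tau^kB$ leaves the union of the two pieces unchanged, and adds $\pm k$ copies of $\gamma$ to the meridian of $\gamma$. Scale the cusp torus so that $\gamma$ is the translation by $1$ and the original meridian is the translation by $\pm t_\gamma+ih_\gamma$. The torus has area $h_\gamma$, which gives the formula. The inequality is $2|t|h\le t^2+h^2$.
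\end{proof}

\subsection{Random walks}\label{walks}
Let $\mu$ be as in Theorem \ref{main}, and let $\Gamma$ be the subgroup generated by its support. Choose $q\ge1$ such that $\supp\mu^{*q}$ contains the identity. The sets $\supp\mu^{*jq}$ increase with $j$. Their union $G_0$ is closed under products and contains the $q$-th power of every element of $\Gamma$, so it is a group. If $x\in\supp\mu$, then every $f\in\Gamma$ satisfies $fx^j\in G_0$ for some $0\le j<q$. Thus $G_0$ has finite index in $G$. Every finite subset of $G_0$ lies in the support of a single convolution power of $\mu$.

\section{Deviation inequalities and a smoothing lemma}\label{criteria}

\subsection{The criterion of Mathieu and Sisto}
Let $F\colon G\to\R$. The sequence $F(Z_n)$ is a defective adapted cocycle in the terminology of \cite{MS}, with defect
\[
\Psi_{m,n}=F(Z_m)+F(Z_m^{-1}Z_{m+n})-F(Z_{m+n}).
\]

\begin{thm}[{\cite[Theorems 3.3, 4.1 and 4.2]{MS}}]\label{ms}
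Suppose that $\E F(Z_1)^2<\infty$ and $\sup_{m,n\ge1}\E\Psi_{m,n}^2<\infty$. Then the limits $v=\lim\E F(Z_n)/n$ and $\sigma^2=\lim\Var(F(Z_n))/n$ exist and are finite, and $(F(Z_n)-vn)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$.
\end{thm}

\subsection{Functions with almost constant increments}
The next lemma lets us pass from long intervals to short ones. It matters that the first error term is proportional to $\theta$.

\begin{lem}\label{smooth}
Let $r\ge1$, $s>0$ and $0<\eta\le1/10$. Suppose that $F\colon\{0,1\}^r\to\R$ increases by an amount in $[(1-\eta)s,(1+\eta)s]$ whenever one coordinate is changed from $0$ to $1$. Let $\xi$ be uniform on $\{0,1\}^r$. For each $x\in\R$ there is $\theta\ge0$ such that, for all $t\ge s/\eta$,
\[
\Big|\frac1t\,\PP\big(F(\xi)\in[x,x+t]\big)-\theta\Big|\le3\eta\theta+\frac{Ct}{s^2r},
\]
where $C$ is a universal constant.
\end{lem}
\begin{proof}
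Generate $\xi$ by ordering the coordinates uniformly at random and setting the first $B$ of them to $1$, where $B$ is an independent $\mathrm{Bin}(r,1/2)$ variable. Condition on the order. Then $F(\xi)=u(B)$, where the increments of $u$ lie in $[(1-\eta)s,(1+\eta)s]$. Extend $u$ to $\Z$ with increments $s$, and let $j_0$ be the least integer with $u(j_0)\ge x$.

The integers $j$ with $u(j)\in[x,x+t]$ are $j_0,\dots,j_0+n_t-1$, where
\[
|n_t-t/s|\le2\eta t/s+1\le3\eta t/s.
\]
The binomial law satisfies $|\PP(B=j+1)-\PP(B=j)|\le C/r$ for all $j\in\Z$. So the conditional probability of our event differs from $n_t\PP(B=j_0)$ by at most $Cn_t^2/r$. Divide by $t$, average over the order, and let $\theta$ be the average of $\PP(B=j_0)/s$.
\end{proof}

\section{Deterministic estimates for the volume}\label{determ}

We now describe a configuration that allows us to cut a closed manifold at a known cost. In Section \ref{final} we show that random manifolds contain it.

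\begin{defin}
Let $M=M(U,U')$ or $M=T_f$, and let $Q_1,\dots,Q_r$ be pants decompositions, with $r\ge1$. Put $(Q_0,Q_{r+1})=(U,U')$ in the first case and $(Q_0,Q_{r+1})=(f^{-1}Q_r,fQ_1)$ in the second. The sequence $Q_1,\dots,Q_r$ is a \emph{chain} in $M$ if $W(Q_i,Q_{i+1})$ is hyperbolic for $0\le i\le r$. The \emph{weight} of the term $Q_i$ is $\kappa_i=\kappa(Q_{i-1},Q_i,Q_{i+1})$. An \emph{$\eps$-chain} is a chain whose weights are all at most $\eps$.
\end{defin}

Place the terms of a chain on level surfaces, in order. For $S\subseteq\{1,\dots,r\}$, let $M_S$ be the complement in $M$ of the terms with index in $S$. If these terms form a chain, then by Subsection \ref{pieces} the manifold $M_S$ is hyperbolic, and its volume is the sum of the volumes of its pieces. In a mapping torus, the terms are ordered cyclically.

\begin{lem}\label{chain}
For every $\eta>0$ there is $\eps_0>0$ with the following property. Let $Q_1,\dots,Q_r$ be an $\eps$-chain in $M$, with $\eps\le\eps_0$, and let $S$ consist of one or two indices. Then $M$ is hyperbolic, $(Q_i)_{i\in S}$ is a chain, and
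\[
\Big|\vol(M_S)-\vol(M)-\pi^2\sum_{i\in S}\kappa_i\Big|\le\eta\eps .
\]
We may also require that $|\vol(M_S)-\vol(M)|\le1$.
\end{lem}

The constant $\eps_0$ does not depend on $r$. The total weight of the chain can be large, so Theorem \ref{filling} does not allow us to fill all the terms at once. We fill them one at a time, in an order that keeps the errors from accumulating.

\begin{proof}
All the terms $o(\eps)$ below are universal.

\begin{claim}\label{onestep}
Let $\eps$ be small, and delete one term from a $2\eps$-chain with at least two terms. The result is a chain. The weights of the terms adjacent to the deleted one change by $o(\eps)$, and the other weights do not change.
\end{claim}
\begin{proof}
Let $Q$ be the deleted term, and let $W(A,Q)$ and $W(Q,B)$ be the pieces next to it. Their union along $\Sigma\setminus Q$ has non-empty geodesic boundary. In its double, the meridians of the two copies of $Q$ have weight at most $4\eps$. Filling them gives the double of $W(A,B)$, which is hyperbolic by Theorem \ref{filling}(1). So we obtain a chain. The weight of a term depends only on the pieces next to it, so only the terms adjacent to $Q$ can be affected.

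Let $Q'$ be such a term. Let $N$ be the complement of the original chain, and let $\kappa$ and $\kappa'$ be the weights of $Q$ and $Q'$ in $N$. Let $N_1$ be obtained from $N$ by filling $Q$, and $N_2$ by filling both $Q$ and $Q'$. We must estimate the weight $\kappa''$ of $Q'$ in $N_1$.

By Theorem \ref{filling}(1), $N_2$ is hyperbolic, and $Q'$ is isotopic in it to a geodesic link of length at most $28\eps$. The complement of this link is $N_1$, so Theorem \ref{filling}(2) gives $\kappa''\le28\eps$. Therefore Theorem \ref{filling}(1) applies to all three fillings:
\begin{align*}
\vol(N)-\vol(N_1)&=\pi^2\kappa+o(\eps),\\
\vol(N_1)-\vol(N_2)&=\pi^2\kappa''+o(\eps),\\
\vol(N)-\vol(N_2)&=\pi^2(\kappa+\kappa')+o(\eps).
\end{align*}
It follows that $\kappa''=\kappa'+o(\eps)$.
\end{proof}

The indices outside $S$ form maximal runs of consecutive indices, which we delete one run at a time. Number the terms of a run $1,\dots,j$, and delete them in the reverse of the order $1,j,2,j-1,\dots$. The deleted part is then always an interval, which grows alternately on its two sides.

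Each deletion affects only the terms that are adjacent to this interval immediately afterwards. A term of the run is affected at most twice before it is deleted. A term of $S$ is affected at most twice from each side. By induction using Claim \ref{onestep}, every weight stays within $o(\eps)$ of its initial value, so we have a $2\eps$-chain at every step.

We end with the chain $(Q_i)_{i\in S}$, whose weights are $\kappa_i+o(\eps)$. Applying Theorem \ref{filling}(1) to the filling of $M_S$ that gives $M$ completes the proof.
\end{proof}

\section{Bounds on the defect and the limit theorems}\label{final}

The main estimate of this section is the following.

\begin{thm}\label{defect}
Let $\mu$ be as in Theorem \ref{main}, and let $\Psi_{m,n}$ be the defect of the function $F(f)=\vol(M_f)$. Then
\[
\sup_{m,n\ge1}\E\Psi_{m,n}^2<\infty\qquad\text{and}\qquad\sup_{n\ge1}\E|\vol(M_{Z_n})-\vol(T_{Z_n})|^2<\infty .
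\]
\end{thm}

Before proving it, we construct chains in random manifolds.

\subsection{Cutting words}\label{words}
Let $G_0$ be as in Subsection \ref{walks}, and fix $d\ge1$ with $\tau^d\in G_0$. Set $\delta=2^{-15}$ and $J=(D+1)/\delta$. Take $b_1,\dots,b_J$ from Lemma \ref{spread} and put $a=b_1^{-1}b_2$. Then $W(P,aP)$ is hyperbolic. By Lemma \ref{twist}, the function
\[
\phi(k)=\kappa(a^{-1}P,P,\tau^kaP)
\]
is asymptotic to a positive multiple of $k^{-2}$.

Let $k$ be a multiple of $d$ and set $\eps=\phi(k)$. We take $k$ large enough that $\phi(2k)\le\eps$ and that Lemma \ref{chain} applies with $\eta=1$. Choose a multiple $K$ of $d$ with $K\ge D/\eps$. From now on the constants $c,C>0$ may depend on $\mu$ and $k$.

A \emph{label} is a pair $(i,j)\in\{1,\dots,J\}^2$, and we write $b(i,j)=b_i$. Given an \emph{entry label} $\alpha=(i,j)$, a \emph{bit} $\xi\in\{0,1\}$ and an \emph{exit label} $\beta=(i',j')$, define the \emph{cutting word}
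\[
\mathsf s(\alpha,\xi,\beta)=b_i\,\tau^{jK}a\,\tau^{(1+\xi)k}a\,\tau^{j'K}\,b_{i'}^{-1}\in G_0 .
\]
When it follows a prefix $u\in G$, it determines three pants decompositions
\begin{equation}\label{three}
Q^-=ub_iP,\qquad Q^0=ub_i\tau^{jK}aP,\qquad Q^+=u\,\mathsf s(\alpha,\xi,\beta)\,b_{i'}P .
\end{equation}
Since $\tau P=P$, both $W(Q^-,Q^0)$ and $W(Q^0,Q^+)$ are copies of $W(P,aP)$, and
\begin{equation}\label{middle}
\kappa(Q^-,Q^0,Q^+)=\phi\big((1+\xi)k\big)\le\eps .
\end{equation}
Note also that $Q^0=u\,\mathsf s(\alpha,\xi,\beta)\,b_{i'}\tau^{-j'K}a^{-1}P$.

We say that a label $(i,j)$ \emph{accepts} an end $A$ if $W(A,b_iP)$ is hyperbolic and
\begin{align*}
\kappa(A,\ b_iP,\ b_i\tau^{jK}aP)&\le\eps&&\text{for an entry label,}\\
\kappa(b_i\tau^{-jK}a^{-1}P,\ b_iP,\ A)&\le\eps&&\text{for an exit label.}
\end{align*}
These are the conditions for $Q^-$ to follow $uA$ in an $\eps$-chain, and for $Q^+$ to precede $u\,\mathsf s(\alpha,\xi,\beta)A$. Neither involves the bit.

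\begin{lem}\label{accept}
For every end $A$, a uniformly chosen entry label accepts $A$ with probability at least $1-\delta$. The same holds for exit labels.
\end{lem}
\begin{proof}
By Lemma \ref{spread}, hyperbolicity fails for at most one $i$. Fix any other $i$, translate by $b_i^{-1}$, and apply Lemma \ref{twist}. For each $\gamma\in P$, at most one $j$ satisfies $|t_\gamma+jK|<K/2$. So for all but at most $D$ values of $j$, the weight is at most $D/K\le\eps$. The probability of rejection is at most $(D+1)/J=\delta$.
\end{proof}

Let $\mathsf u$ be the law of the cutting word when $\alpha,\xi,\beta$ are independent and uniform. By Subsection \ref{walks}, there are $R\ge1$, $p\in(0,1)$ and a probability measure $\nu$ such that
\[
\mu^{*R}=p\,\mathsf u+(1-p)\nu .
\]
The measure $\nu$ has a finite second moment. A \emph{block} is a product of $R$ consecutive increments. We generate independent blocks $z_1,\dots,z_m$ as follows. For each index $i$, we sample independently $\alpha_i,\xi_i,\beta_i$, an element $y_i$ with law $\nu$, and a mark that is present with probability $p$. We set $z_i=\mathsf s(\alpha_i,\xi_i,\beta_i)$ if $i$ is marked, and $z_i=y_i$ otherwise. In both cases $|z_i|\le C+|y_i|$.

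\subsection{Chains in a random word}
Put $z=z_1\cdots z_m$. A \emph{closing} is either a pair of handlebodies $(U,U')$, which gives the manifold $M(U,zU')$, or an element $y\in G$, which gives $T_{zy}$.

\begin{prop}\label{pivots}
Given at most four closings, there is a random set $\Pi$ of marked indices with the following properties.
\begin{enumerate}
\item If $\Pi\neq\emptyset$, the triples \eqref{three} of the indices in $\Pi$, taken in order, form an $\eps$-chain in each of the closed manifolds.
\item Changing the bits $\xi_i$ with $i\in\Pi$ does not change $\Pi$.
\item Let $1\le l\le m$. Conditionally on $y_1,\dots,y_m$, with probability at least $1-Ce^{-cl}$, the set $\Pi$ has at least $cl$ elements in each of $[1,l]$ and $(m-l,m]$.
\end{enumerate}
The constants do not depend on $m$ or on the closings.
\end{prop}

\begin{proof}
For $x\in G$, call $(\beta,x,\alpha)$ \emph{compatible} if the exit label $\beta$ accepts $x\,b(\alpha)P$ and the entry label $\alpha$ accepts $x^{-1}b(\beta)P$. We use two tests.

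Marked indices $i<j$ pass the \emph{inner test} if $(\beta_i,\,z_{i+1}\cdots z_{j-1},\,\alpha_j)$ is compatible. Marked indices $i\le j$ pass the \emph{outer test} if, with $x^-=z_1\cdots z_{i-1}$ and $x^+=z_{j+1}\cdots z_m$,
\begin{itemize}
\item for each closing $(U,U')$, the label $\alpha_i$ accepts $(x^-)^{-1}U$ and $\beta_j$ accepts $x^+U'$;
\item for each closing $y$, the triple $(\beta_j,\,x^+yx^-,\,\alpha_i)$ is compatible.
\end{itemize}
Each test consists of at most eight conditions, and each condition asks a label to accept an end that does not depend on that label. By Lemma \ref{accept}, conditionally on everything except the labels at $i$ and $j$, a test fails with probability at most $8\delta=2^{-12}$.

Start with the ordered list of marked indices. In the first phase, as long as two neighbors in the list fail the inner test, delete the leftmost such pair. In the second phase, as long as the list is non-empty and its first and last elements fail the outer test, delete them. Let $\Pi$ be what remains.

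Neighbors in $\Pi$ pass the inner test, and its extreme elements pass the outer test. Together with \eqref{middle}, this gives (1). An element of $\Pi$ is in the list at all times. So it never lies strictly between a pair that takes the inner test, or strictly outside a pair that takes the outer test. Its bit is therefore never used, which gives (2).

For (3), condition also on the marks, and renumber the marked indices as $1,\dots,N$. Let $1\le h\le N/2$. We show that, with probability at least $1-5\cdot2^{-h}$, the set $\Pi$ contains at least $h/4$ of the first $h$ marked indices and at least $h/4$ of the last $h$.

Call a family of pairs \emph{non-crossing} if no index is used twice and the intervals spanned by the pairs are disjoint or nested. Order such a family by increasing length. The inner test of a pair does not involve the labels of any later pair. Hence a given non-crossing family of $e$ pairs fails all its inner tests with probability at most $2^{-12e}$. There are at most $3^t$ non-crossing families in $[1,t]$. So, outside an event of probability at most
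\[
\sum_{t\ge h}3^t\,2^{-3t}\le2\cdot2^{-h},
\]
no interval $[1,t]$ with $t\ge h$ contains a non-crossing family of at least $t/4$ failing pairs.

Assume this. The pairs deleted in the first phase are non-crossing, and every index between the members of a deleted pair is deleted too. Let $t\ge h$ be minimal such that no deleted pair has exactly one member in $[1,t]$. Then all of $(h,t]$ is deleted. If fewer than $h/2$ elements of $[1,h]$ survived the first phase, then $[1,t]$ would contain more than $t/4$ deleted pairs, a contradiction. So at least $h/2$ survive. The same argument applies to the last $h$ indices.

For the second phase, let $e=\lceil h/4\rceil$, and consider indices
\[
i_1<\dots<i_e\le h,\qquad N-h<j_e<\dots<j_1 .
\]
The outer test of one of the pairs $(i_1,j_1),\dots,(i_e,j_e)$ does not involve the labels of any later pair. So all these tests fail with probability at most $2^{-3h}$. There are at most $4^h$ choices of indices. Outside a further event of probability $2^{-h}$, the second phase therefore deletes fewer than $h/4$ pairs. This proves our assertion.

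Finally, take $h=\lfloor pl/4\rfloor$. With probability at least $1-Ce^{-cl}$, each of $[1,l]$ and $(m-l,m]$ contains at least $2h$ marked indices. This gives (3) for large $l$, and small values of $l$ are absorbed in $C$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{defect}]
We will use the following observation twice. Let $\mathcal Y$ be a $\sigma$-field, and let $B_1\le B_2\le\cdots$ be non-negative $\mathcal Y$-measurable variables. Suppose that a variable $Y$ satisfies
\begin{equation}\label{tail}
\E B_l^2\le Cl^2\quad\text{and}\quad\PP(|Y|>B_l\mid\mathcal Y)\le Ce^{-cl}\qquad\text{for all }l\ge1 .
\end{equation}
Then $\E Y^2\le\E B_1^2+\sum_{l}Ce^{-cl}\,\E B_{l+1}^2$, which is bounded in terms of $c$ and $C$.

\medskip\noindent\textbf{Step 1: the defect.}
Put $N=m+n$ and $V(i,j)=\vol M(Z_iH,Z_jH)$, so that
\[
\Psi_{m,n}=V(0,m)+V(m,N)-V(0,N).
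\]
Divide $[0,N]$ into blocks, starting from the time $m$ in both directions, and generate the complete blocks as in Subsection \ref{words}. For the at most two incomplete blocks, let $y_i$ denote the product of their increments. Let $\mathcal Y$ be generated by all the $y_i$.

For $l\ge1$, set $m^-=\max(m-Rl,0)$ and $m^+=\min(m+Rl,N)$. Then
\begin{equation}\label{local}
\Psi_{m,n}=V(m^-,m)+V(m,m^+)-V(m^-,m^+)-\Delta^--\Delta^+,
\end{equation}
where
\begin{align*}
\Delta^-&=V(0,N)+V(m^-,m)-V(0,m)-V(m^-,N),\\
\Delta^+&=V(m^-,N)+V(m,m^+)-V(m^-,m^+)-V(m,N).
\end{align*}

If $m^-=0$, then $\Delta^-=0$. Otherwise, let $z$ be the product of the $l$ blocks in $[m^-,m]$, and condition on $\mathcal Y$ and on the blocks outside this window. The four terms of $\Delta^-$ are the volumes of the manifolds $M(U,zU')$ with
\[
U\in\{H,\ Z_{m^-}^{-1}H\},\qquad U'\in\{H,\ Z_m^{-1}Z_NH\}.
\]
By Proposition \ref{pivots}, with probability at least $1-Ce^{-cl}$ these four manifolds have a common $\eps$-chain. If $Q$ is its first term, Lemma \ref{chain} gives
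\[
\big|\vol M(U,zU')-w(U,Q)-w(Q,zU')\big|\le1
\]
in all four cases. The volumes of the pieces cancel in $\Delta^-$, so $|\Delta^-|\le4$. The same argument in the window $[m,m^+]$ bounds $\Delta^+$.

Let $B_l=C\sum_i(1+|y_i|)$, where the sum runs over the blocks in $[m^-,m^+]$. For $C$ large, \eqref{local} and Lemma \ref{linear} show that \eqref{tail} holds for $Y=\Psi_{m,n}$, uniformly in $m$ and $n$.

\medskip\noindent\textbf{Step 2: comparison of the two models.}
Write $Z_n=z_1\cdots z_my$, where $m=\lfloor n/R\rfloor$ and $y$ is a product of fewer than $R$ increments. Let $\mathcal Y$ be generated by $y,y_1,\dots,y_m$, and put
\[
B_l=C\Big(1+|y|+\sum_{i\le l\text{ or }i>m-l}(1+|y_i|)\Big).
\]
For $l\ge m$, both volumes are at most $B_l$ by Lemma \ref{linear}.

For $l<m$, apply Proposition \ref{pivots} to the closings $(H,yH)$ and $y$, which give $M_{Z_n}$ and $T_{Z_n}$. With conditional probability at least $1-Ce^{-cl}$, the set $\Pi$ meets both $[1,l]$ and $(m-l,m]$. Let $Q$ and $Q'$ be the first and last terms of the chain. By Lemma \ref{chain},
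\begin{align*}
\big|\vol(M_{Z_n})-w(H,Q)-w(Q,Q')-w(Q',Z_nH)\big|&\le1,\\
\big|\vol(T_{Z_n})-w(Q,Q')-w(Q',Z_nQ)\big|&\le1 .
\end{align*}
The term $w(Q,Q')$ cancels in the difference. We have $Q=fP$ and $Q'=Z_nf'P$, where $f$ and $f'$ are each a product of one $b_i$ with some of $y^{-1}$, the first $l$ blocks, and the inverses of the last $l$ blocks. Lemma \ref{linear} bounds the three remaining terms by a constant times $1+|f|+|f'|$. So \eqref{tail} holds for $Y=\vol(M_{Z_n})-\vol(T_{Z_n})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first obtain the CLT with a possibly zero variance. We then compute the effect of the bits, and deduce positivity and the local theorem.

\medskip\noindent\textbf{Step 1.}
By Lemma \ref{linear} and Theorem \ref{defect}, Theorem \ref{ms} applies to $V_n=\vol(M_{Z_n})$. It gives $v$ and $\sigma\ge0$ such that $\Var(V_n)/n\to\sigma^2$ and $(V_n-vn)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$. Since $|\E V_{m+n}-\E V_m-\E V_n|\le C$, Fekete's lemma applied to $C\pm\E V_n$ gives $|\E V_n-vn|\le C$. The second bound of Theorem \ref{defect} transfers all these statements to $\vol(T_{Z_n})$. From now on $V_n$ denotes either volume.

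\medskip\noindent\textbf{Step 2.}
Fix $\ell>0$ and $0<\eta\le1/10$. Write $Z_n=z_1\cdots z_my$ as above, and take $\Pi$ for the closings $(H,yH)$ and $y$. Condition on $\Pi$ and on all the data other than the bits $(\xi_i)_{i\in\Pi}$. By Proposition \ref{pivots}(2), these bits are still independent and uniform, and $V_n$ is a function $F$ of them.

Fix $i\in\Pi$ and fix the other bits. Then $Z_n=u\,\tau^{(1+\xi_i)k}u'$, where $u$ and $u'$ do not depend on $\xi_i$, and the middle term of the triple at $i$ is $uP$. The complement of this term has volume
\[
w(u^{-1}H,P)+w(P,u'H)\quad\text{in }M_{Z_n},\qquad w(P,u'uP)\quad\text{in }T_{Z_n}.
\]
Neither depends on $\xi_i$. For both values of $\xi_i$, the term $uP$ belongs to an $\eps$-chain, and its weight is given by \eqref{middle}. By Lemma \ref{chain}, changing $\xi_i$ from $0$ to $1$ increases $F$ by
\[
\pi^2\big(\phi(k)-\phi(2k)\big)+o(\eps)=\tfrac34\pi^2\eps\,(1+o(1))\qquad\text{as }k\to\infty,
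\]
uniformly in $n$ and in all the data. Put $s=\frac34\pi^2\eps$. We fix $k$ so large that these increments lie in $[(1-\eta)s,(1+\eta)s]$ and that $s\le\eta\ell$. By Proposition \ref{pivots}(3) with $l=m$,
\begin{equation}\label{many}
\PP(|\Pi|\ge cn)\ge1-Ce^{-cn}.
\end{equation}

The variables $2\xi_i-1$, $i\in\Pi$, are conditionally orthonormal, and each has conditional covariance at least $s/4$ with $F$. By Bessel's inequality, the conditional variance of $V_n$ is at least $|\Pi|s^2/16$. With \eqref{many}, this gives $\sigma>0$. Since $V_n\ge0$ and the limit law is a non-degenerate Gaussian, we also have $v>0$. This proves (1) and (2).

\medskip\noindent\textbf{Step 3.}
Apply Lemma \ref{smooth} to $F$ on the event in \eqref{many}, and average. For every $x\in\R$ we obtain $\theta_n(x)\ge0$ such that, for all $t\ge\ell$,
\begin{equation}\label{scales}
\Big|\frac1t\,\PP\big(V_n\in[x,x+t]\big)-\theta_n(x)\Big|\le3\eta\,\theta_n(x)+C_1\Big(\frac tn+e^{-cn}\Big).
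\end{equation}
Here $C_1$ and $c$ depend on $\mu$, $\ell$ and $\eta$, but not on $n$, $x$ or $t$.

Write $\varphi_n(x)=\varphi\big((x-vn)/(\sigma\sqrt n)\big)$, and first take $t=\lambda\sqrt n$ for a fixed $\lambda>0$. The distribution functions in (2) converge uniformly, and $\varphi$ is $1$-Lipschitz. Therefore
\[
\Big|\frac{\sigma\sqrt n}{t}\,\PP\big(V_n\in[x,x+t]\big)-\varphi_n(x)\Big|\le\frac\lambda\sigma+o(1)
\]
as $n\to\infty$, uniformly in $x$. Since $\varphi\le1$ and $3\eta\le3/10$, inequality \eqref{scales} gives
\[
|\sigma\sqrt n\,\theta_n(x)-\varphi_n(x)|\le5\eta+C_2\lambda+o(1),
\]
where $C_2$ does not depend on $\lambda$. As $\lambda$ is arbitrary,
\[
\limsup_{n\to\infty}\ \sup_x|\sigma\sqrt n\,\theta_n(x)-\varphi_n(x)|\le5\eta .
\]
Now take $t=\ell$ in \eqref{scales}. We get
\[
\limsup_{n\to\infty}\ \sup_x\Big|\frac{\sigma\sqrt n}{\ell}\,\PP\big(V_n\in[x,x+\ell]\big)-\varphi_n(x)\Big|\le10\eta .
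\]
The left-hand side does not depend on $\eta$, so it vanishes. This proves (3).
\end{proof}

\subsection{The case of a punctured surface}\label{punct}
Now let $\Sigma$ have genus $g$ and $b\ge1$ punctures, with $D=3g-3+b\ge1$, and let $G$ be its mapping class group. Hyperbolic mapping tori are then cusped manifolds of finite volume.

\begin{cor}
Let $\mu$ be a probability measure on $G$ that satisfies the hypotheses of Theorem \ref{main}. Then conclusions (1), (2) and (3) hold for $V_n=\vol(T_{Z_n})$, for some $v>0$ and $\sigma>0$.
\end{cor}
\begin{proof}
We allow only pants decompositions as ends. We replace $H$ by $P$, and $M(U,U')$ by the piece $W(U,U')$, whose volume is set to $0$ if it is not hyperbolic. The boundary of a piece still consists of thrice-punctured spheres. The first case of Lemma \ref{thurston} holds, with the punctures included in the parabolic locus, and the cusps at the punctures glue as in Subsection \ref{pieces}.

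Three modifications are needed. In Lemma \ref{spread}, we take the $b_i$ to be widely spaced powers of a pseudo-Anosov element of $G_0$. For $i\ne i'$, every curve of $b_iP$ then crosses every curve of $b_{i'}P$, so a pants decomposition shares a curve with at most one $b_iP$. In Lemma \ref{linear}, we triangulate a compact core of $\Sigma$. In Lemma \ref{chain} for $M=W(U,U')$, we apply Theorem \ref{filling} to the doubles, and fill each term together with its mirror image. This multiplies all weights and all volume differences by two, so the conclusion is the same.

Theorem \ref{filling} allows unfilled cusps, so the rest of Sections \ref{determ} and \ref{final} applies as written.
\end{proof}

For $j\ge3$, the braid group on $j$ strands maps onto a finite index subgroup of the mapping class group of the sphere with $j+1$ punctures. The mapping torus of a braid is the complement in $S^3$ of its closure and its axis. Hence the three conclusions hold for the volume of this link complement, for every random walk on the braid group with a finite second moment whose support generates the group as a semigroup.

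\end{document}
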